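\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\tr}{tr}
\def\m{\mathfrak m}
\def\Tc{\mathcal T}

\begin{document}

\title[A Penrose inequality for arbitrary conformal infinity]{An asymptotically sharp Penrose inequality for arbitrary conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Penrose inequality with optimal leading constant for asymptotically locally hyperbolic $3$-manifolds of scalar curvature at least $-6$. The metric at infinity is arbitrary, and nothing is assumed about the topology of the manifold or of its horizon. The argument uses a minimization problem involving area, capacity and volume, together with a differential inequality for the renormalized area of minimal surfaces. It follows that, for every metric at infinity, the least mass compatible with a large horizon is asymptotic to the mass of the planar black hole with the same ratio of horizon area to area at infinity. As an application we show that the mass aspect of nearly optimal data is equidistributed.
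\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be an asymptotically locally hyperbolic (ALH) $3$-manifold with scalar curvature $R\geq-6$, bounded by an outermost minimal surface of area $A$. If its conformal infinity $(N,h)$ has constant curvature $\epsilon$, then the Penrose conjecture predicts that the mass satisfies
\begin{equation}\label{conj}
\m\geq\frac12\left(r^3+\epsilon r\right),\qquad r=\left(\frac{A}{|N|}\right)^{1/2},
\end{equation}
with equality for the Kottler black holes \cite{Gi,CS}. The asymptotically flat analogue is due to Huisken--Ilmanen \cite{HI} and Bray \cite{Br}, but Neves \cite{Ne} showed that the inverse mean curvature flow does not converge well enough to give (\ref{conj}). De Lima and Gir\~ao \cite{dLG}, sharpening \cite{DGS}, proved (\ref{conj}) and its higher dimensional versions for graphs with a star-shaped, mean convex horizon. Lee and Neves \cite{LN} treated nonpositive mass aspect under a hypothesis on the genus of the horizon, and Ambrozio \cite{Am} treated perturbations of the model. For round infinity, a proof of (\ref{conj}) has recently been announced in \cite{O}; we do not use it.

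All these results rely on closeness to the Kottler family, either in the geometry at infinity or in the topology. It is natural to ask what remains true without it. Some correction is needed, since there are ALH manifolds of negative mass with toroidal infinity \cite{HM}, and with higher genus infinity and a toroidal horizon \cite{CDW}. Moreover, the metric $h$ may be prescribed freely. It fixes the time translation at infinity, and the mass depends on $h$ and not only on its conformal class. For general $h$ no explicit black hole is available, and the positivity theorem of Chru\'sciel and Wutte \cite{CW} concerns a suitably weighted energy. We show that the leading term of (\ref{conj}) nevertheless survives in full generality.

The class of ALH manifolds and the mass $\m=\fint_N\mu$, where $\mu$ is the mass aspect, are defined in Section \ref{masssec}. The mean curvature $H$ of a closed surface is the divergence of the unit normal pointing toward infinity. We denote by $A$ the infimum of the areas of closed surfaces homologous to $\Gamma=\partial M$. Thus $A=|\Gamma|$ for an outermost horizon, and $A=0$ if $\Gamma$ is empty.

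\begin{theorem}\label{main}
Let $(N,h)$ be any closed, connected, oriented Riemannian surface and let $\varepsilon>0$. There is $C=C(h,\varepsilon)$ such that every ALH $3$-manifold with conformal infinity $(N,h)$, with $R\geq-6$, and with $H\leq0$ along its boundary satisfies
\begin{equation}\label{penrose}
\m\geq\left(\frac12-\varepsilon\right)\left(\frac{A}{|N|}\right)^{3/2}-C.
\end{equation}
\end{theorem}

The horizon may have any number of components, of any genus. In general neither $\varepsilon$ nor $C$ can be removed, as shown by the Kottler metrics with $\epsilon=-1$ and by the solitons in \cite{HM}, respectively. The constant $1/2$ is optimal for each individual $h$.

\begin{theorem}\label{main2}
Let $\m_h(r)$ be the infimum of the mass over the manifolds in Theorem \ref{main} with $A\geq r^2|N|$. Then, for every $h$,
\[
\lim_{r\to+\infty}\frac{\m_h(r)}{r^3}=\frac12 .
\]
\end{theorem}

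Since Theorem \ref{main} applies to all metrics in a conformal class, it also determines how the energy of nearly optimal data is distributed.

\begin{corollary}\label{equi}
Consider a sequence of manifolds as in Theorem \ref{main}, with the same $(N,h)$, such that $r_j=(A_j/|N|)^{1/2}\to+\infty$ and $\m_j/r_j^3\to1/2$. Then $\mu_j/\m_j\to1$ in the sense of distributions on $N$.
\end{corollary}

We do not determine the term of order $r$ in $\m_h(r)$, and our argument is restricted to dimension three.

Let us explain the proof. We double $M$ across the horizon and minimize a combination of area, capacity and volume, both over domains and over a parameter describing the planar Kottler metric. The minimizer has a sharp lower bound for its capacity. Its Euler--Lagrange equation makes its boundary trapped after a conformal change built from the capacitary potential, and this change lowers the energy by almost $r^3/2$. It remains to show that the deformed energy is not too negative. For this we study minimal surfaces anchored on small circles at infinity.

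Several ingredients have predecessors. Doubling, and the comparison of mass with capacity, go back to \cite{Br}. Functionals combining area and Dirichlet energy are studied in \cite{ACKS}. The curvature condition satisfied by the deformed metric is a strict form of the one used for Gromov's $\mu$-bubbles \cite{Gro}. Our estimate on surfaces adapts the use of parallel curves by Brendle and Hung \cite{BH} in their proof of the Horowitz--Myers conjecture. The auxiliary inequality (\ref{ent}) is of the kind predicted in \cite{LLOSV}, and the idea of comparing the second variation of renormalized area with the energy density comes from \cite{KL}.

Section \ref{masssec} collects the facts we need about the mass. The variational problem is treated in Section \ref{varsec} and the minimal surfaces in Section \ref{minsec}. The theorems are proved in Section \ref{proofsec}, with two technical steps deferred to Appendices \ref{asymp} and \ref{glob}.

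\section{Mass-type invariants for arbitrary conformal infinity}\label{masssec}

\begin{definition}\label{alh}
A complete, connected, oriented $3$-manifold $(M,g)$ with compact, possibly empty, boundary is {\em ALH} with conformal infinity $(N,h)$ if the complement of a compact set is $(0,x_0)\times N$ with
\[
g=x^{-2}(dx^2+h_x),\qquad h_x=h+x^2h_2+x^3h_3+O(x^4),\qquad \tr_hh_2=-K_h,
\]
where $h_x$ is smooth up to $x=0$ and $K_h$ is the Gauss curvature. Its {\em mass aspect} and {\em mass} are $\mu=\frac34\tr_hh_3$ and $\m=\fint_N\mu$.
\end{definition}

The condition on $\tr_hh_2$ is equivalent to the integrability of $x^{-1}(R+6)$. The trace-free part of $h_2$ is unrestricted. When $K_h=\epsilon$ and $h_2=-\epsilon h/2$, the number $\m$ is the mass integral of \cite{CH} for the standard static potential, normalized as in \cite{dLG}. The slices $\{x=\mathrm{const}\}$ have mean curvature
\begin{equation}\label{Hexp}
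H=-\Delta\log x=2+K_hx^2-2\mu x^3+O(x^4),
\end{equation}
and
\begin{equation}\label{lap}
\Delta=(x\partial_x)^2-Hx\partial_x+x^2\Delta_{h_x}.
\end{equation}
We write $u\in x^jC^\infty$ if $x^{-j}u$ is smooth up to $x=0$, and we denote its boundary value by $u_j$.

\begin{proposition}\label{basic}
Let $(M,g)$ be ALH.
\begin{enumerate}
\item It is also ALH with respect to $\hat h=e^{2\omega}h$. We have $\hat x=e^\omega x(1+O(x^2))$, the coordinates along $N$ change by $O(x^2)$, and $\hat\mu=e^{-3\omega}\mu$.
\item If $u\in x^3C^\infty$, then $e^{-2u}g$ is ALH with the same $h$, with defining function $x(1+O(x^3))$ and with mass aspect $\mu-4u_3$.
\item A positive harmonic function $\psi$ on the end which tends to zero lies in $x^2C^\infty$, and $\psi_2>0$. A solution of $\Delta\varphi=3\varphi$ which tends to zero lies in $x^3C^\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (1), the equation $|d\log\hat x|_g=1$ gives $\log(\hat x/x)=\omega+\omega_2x^2+O(x^4)$. By (\ref{lap}), the Laplacian of this function is $x^2\Delta_h\omega+O(x^4)$, so the claim follows from (\ref{Hexp}). In (2), the new defining function is $x(1-u_3x^3/3+O(x^4))$, and the right-hand side of (\ref{Hexp}) increases by $8u_3x^3+O(x^4)$. The regularity in (3) holds because the resolvent $(-\Delta-j(2-j))^{-1}$ maps $C_c^\infty$ to $x^jC^\infty$ for $j=2,3$ \cite{MM}. Finally, $\psi_2>0$ because $x^2+x^3$ is subharmonic for small $x$.
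\end{proof}

The next proposition replaces the horizon by a second end.

\begin{proposition}\label{double}
Let $(M,g)$ be as in Theorem \ref{main}, with $\Gamma\neq\emptyset$. The double $\hat M$ carries complete smooth metrics with $R>-6$ and two ALH ends modelled on $(N,h)$, whose mass aspects are arbitrarily close to $\mu$, and for which every surface separating the ends has area at least $A-\varepsilon'$, with $\varepsilon'>0$ arbitrarily small.
\end{proposition}

\begin{proof}
Solve $\Delta\varphi=3\varphi$ with $\varphi=1$ on $\Gamma$ and $\varphi\to0$ at infinity. For $U=1+t\varphi$ and $t>0$, the metric $U^4g$ has scalar curvature at least $-6U^{-5}(5U-4)>-6$. By the Hopf lemma its boundary has $H<0$. Areas have not decreased, and $\mu$ has changed by $O(t)$.

In Fermi coordinates at $\Gamma$, the metric $d\rho^2+(1-B\rho^2)g|_\Gamma$ doubles smoothly and has positive scalar curvature near $\Gamma$ if $B$ is large. By \cite[Theorem 5]{BMN} we may interpolate between the two metrics in a thin collar, keeping $R>-6$ and changing the metric arbitrarily little in $C^0$. The folding map $\hat M\to M$ is then almost $1$-Lipschitz, and it sends a separating surface to a cycle homologous to $\Gamma$.
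\end{proof}

Our conformal deformation does not preserve the condition $R\geq-6$. It produces data of the following kind.

\begin{definition}\label{adm}
Let $0\leq b<1$ and $0<\delta\leq1-b^2$. A triple $(M,g,q)$ is {\em $(\delta,b)$-admissible} if $(M,g)$ is ALH, $q\geq1$ is a smooth function with $q-1\in x^3C^\infty$, and
\begin{equation}\label{dec}
R+6q^2-4|\nabla q|\geq2\delta(q-1)^2\ \text{ in }M,\qquad H\leq2bq\ \text{ on }\partial M.
\end{equation}
We write $q=1+q_3x^3+O(x^4)$.
\end{definition}

These are strict forms of the dominant energy condition and of the trapping condition for the umbilic data $(g,qg)$. Under a conformal change of $h$, the coefficients $q_3$ and $u_3$ transform as $\mu$ does.

\section{A variational problem for domains}\label{varsec}

The planar Kottler metric is $ds^2+a(s)h_{\rm flat}$, where
\[
a=\cosh^{4/3}(3s/2),\qquad T=\tanh(3s/2),\qquad s\geq0.
\]
We continue it by a cylinder, setting $a=1$ and $T=0$ for $s<0$. A dot denotes $d/ds$, so that $\dot a=2Ta$. Define
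\[
\phi(s)=\int_s^\infty\frac{d\sigma}{a(\sigma)},\qquad p=\frac1{a\phi}.
\]
Since $T$ is nondecreasing and tends to $1$, we have $p>2T$. Hence $\dot p=p(p-2T)>0$. For $s\geq0$ let $z$ solve
\begin{equation}\label{ric}
\dot z=\tfrac32(1-T^2)-5Tz-2z^2,\qquad z(0)=\tfrac32,
\end{equation}
and put
\[
v=\int_s^\infty z,\qquad \eta=T+z,\qquad \gamma=2T+z,\qquad \alpha=z/p^2.
\]

\begin{proposition}\label{model}
These functions have the following properties.
\begin{enumerate}
\item $\frac54(1-T)\leq z\leq\frac32(1-T)$. In particular, $\frac54\leq\gamma<2$, $0<\eta-1\leq\frac12$ and $z\geq3(\eta-1)$.
\item $\dot\gamma>0$ and $\dot\alpha<0$ for $s>0$.
\item Near $s=\infty$, the functions $v$, $\eta$ and $\sqrt\phi$ are smooth functions of $e^{-s}$. Up to terms of order $e^{-5s}$ we have $v=\eta-1=e^{-3s}$ and $\phi=2^{1/3}e^{-2s}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Substitute $z=k(1-T)$ in (\ref{ric}) and use $\dot T=\frac32(1-T^2)$. The right-hand side minus the left-hand side equals $\frac14(1-T^2)>0$ for $k=5/4$ and $-\frac34(1-T)^2<0$ for $k=3/2$. This proves (1). Inserting these bounds in (\ref{ric}) gives
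\[
-(1-T)\left(3+\tfrac32T\right)\leq\dot z\leq-\tfrac{13}8(1-T^2).
\]
Thus $\dot z<0$ and $\dot\gamma\geq\frac32T(1-T)$, which proves (2). Finally, $Y=e^{-2v}$ solves the linear equation $\ddot Y+5T\dot Y=3(1-T^2)Y$, of which $T$ is a solution. Since $Y\to1$, reduction of order gives
\[
Y=T+\mathrm{const}\cdot T\int_s^\infty T^{-2}\cosh^{-10/3}(3\sigma/2)\,d\sigma,
\]
and (3) follows.
\end{proof}

Now let $(\hat M,g)$ be complete, without boundary, with two ALH ends. Their defining functions are denoted by $x$ and $x'$, and ``infinity'' refers to the first end. Suppose that $F$ contains a neighborhood of the second end and avoids a neighborhood of the first. Its capacity $\Capa F$ is the infimum of $\int|\nabla\psi|^2$ over functions equal to $1$ almost everywhere on $F$ and vanishing near infinity. The minimizer in the energy completion is the {\em capacitary potential} of $F$.

\begin{proposition}\label{var}
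Assume that every surface separating the ends has area at least $A>0$, and let $0<\beta<1$. Then there are $\tau\geq0$ and a smooth closed domain $F$ as above, with connected complement, whose capacitary potential $\psi$ satisfies
\begin{equation}\label{EL}
H=\beta\gamma(\tau)-\frac{\alpha(\tau)}{\beta}|\nabla\psi|^2\ \text{ on }\partial F,\qquad \Capa F\geq\frac{\beta A}{\phi(\tau)}.
\end{equation}
\end{proposition}

\begin{proof}
Replace $g$ by $\beta^2g$ and $A$ by $\beta^2A$. We must then prove (\ref{EL}) with $\beta=1$, and the slices in the first end now have mean curvature tending to $2/\beta>2$. The capacity and the volume in the model are
\[
c(s)=A/\phi(s),\qquad \nu(s)=A\int_0^sa,\qquad\text{so that}\qquad \dot c=Aap^2,\quad\dot\nu=Aa.
\]
Fix $O=\{x'\leq x_2\}$ with $x_2$ small. For $\tau\geq0$ and for sets $F\supset O$ of finite perimeter avoiding a neighborhood of infinity, let $V(F)=|F\setminus O|$ and
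\[
J_\tau(F)=\frac{\Per F-Aa(\tau)+\alpha(\tau)\left(\Capa F-c(\tau)\right)}{\gamma(\tau)}-V(F)+\nu(\tau).
\]
Since $A\dot a+\alpha\dot c-\gamma\dot\nu=0$, we have
\begin{equation}\label{dJ}
\partial_\tau J_\tau(F)=\Big(\frac1\gamma\Big)^{\!\cdot}\left(\Per F-Aa\right)+\Big(\frac\alpha\gamma\Big)^{\!\cdot}\left(\Capa F-c\right).
\end{equation}
Both coefficients are negative for $\tau>0$, by Proposition \ref{model}. We minimize $J$ jointly in $(\tau,F)$.

\smallskip\noindent{\em Step 1: existence.} Choose $x_1$ so that the slices with $x\leq x_1$ have $H>2>\gamma$. By the divergence theorem, intersecting $F$ with $\{x\geq x_1\}$ does not increase $\Per F-\gamma V(F)$. It does not increase the capacity either. We may therefore consider only sets $F\subset\{x\geq x_1\}$ with $J_\tau(F)\leq J_\tau(O)$. Their perimeters and capacities are bounded independently of $\tau$. As $a,c\to\infty$, (\ref{dJ}) is positive for these sets once $\tau$ is large, so $\tau$ may be kept bounded as well. Perimeter and capacity are lower semicontinuous under $L^1$ convergence, and hence a minimizer $(\tau,F)$ exists. Let $\psi$ be its potential and $w=1-\psi$.

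We claim that $F$ contains $O'=\{x'\leq2x_2\}$. Let $1-w'$ be the potential of $O'$. Since $x'$ is superharmonic, $w'\leq Cx'$, and so $p'=\sup_{\partial O'}|\nabla w'|$ tends to zero with $x_2$. The unit normal field of the slices pointing out of $O'$ has negative divergence. This gives
\[
\Per(F\cup O')\leq\Per F,\qquad\int_{\partial O'}w\leq\int_{O'}|\nabla w|.
\]
Put $\zeta=(w-w')_+$ and test the capacity of $F\cup O'$ with $1-w+\zeta$. Since $\zeta=w$ on $O'$,
\begin{align*}
\Capa(F\cup O')-\Capa F&\leq2\int_{\partial O'}|\nabla w'|\,w-\int|\nabla\zeta|^2\\
&\leq\int_{O'\setminus F}\left(2p'|\nabla w|-|\nabla w|^2\right)\leq p'^2|O'\setminus F|.
\end{align*}
If $x_2$ was chosen so that $\alpha(0)p'^2<1$, minimality forces $|O'\setminus F|=0$. Thus the constraint $F\supset O$ is inactive.

\smallskip\noindent{\em Step 2: regularity.} Shrinking $F$ does not increase its capacity. Hence
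\[
\Per F\leq\Per F'+2|F\setminus F'|\qquad\text{whenever }O\subset F'\subset F.
\]
This one-sided minimality has two standard consequences; compare \cite{CC}. First, $|F\cap B_\rho|\geq\rho^3/C$ for small balls centered in the support of $F$. So we may take $F$ closed, and then $w$ vanishes quasi-everywhere on $F$ and is harmonic outside. Second, a smooth surface touching $F$ from outside has $H\leq2$ at the contact point, since otherwise we could cut a small cap off $F$.

By the Riccati comparison along shortest geodesics, $d=\mathrm{dist}(\cdot,F)$ therefore satisfies $\Delta d\leq C$ in the viscosity sense where it is small and positive. A multiple of $d-Cd^2$ is then a superharmonic barrier, so $w\leq Cd$. By interior estimates, $w$ is Lipschitz.

Multiplying $w$ by a cutoff function, we see that a modification of $F$ within a ball $B_\rho$ centered on $\partial F$ increases the capacity by at most $C\rho^3$. So $F$ minimizes perimeter in $B_\rho$ up to an error $C\rho^3$. By Tamanini's theorem \cite{Ta}, $\partial F$ is of class $C^{1,1/2}$, and then $\psi$ is $C^{1,1/2}$ up to the boundary. The first variation gives $H+\alpha|\nabla\psi|^2=\gamma$ weakly, and Schauder estimates show that $\partial F$ and $\psi$ are smooth. The complement of $F$ is connected, because filling a bounded component would decrease $J_\tau$.

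\smallskip\noindent{\em Step 3: the capacity.} Suppose that $\Capa F<c(\tau)$. Then
\begin{equation}\label{big}
\Per F\geq Aa(\tau).
\end{equation}
Indeed, for $\tau=0$ this is our hypothesis on $A$, and for $\tau>0$ it follows from the vanishing of (\ref{dJ}).

The set $\{\psi\geq\ell\}$ has capacity $\ell^{-1}\Capa F$. We label it $F_\sigma$, where $c(\sigma)$ is this capacity. Thus $\sigma$ ranges over $[\sigma_0,\infty)$, with $F_{\sigma_0}=F$ and $\sigma_0<\tau$, where $\sigma_0$ may be negative. Set
\[
D(\sigma)=V(F_\sigma)-\nu(\sigma)+J_\tau(F).
\]
By (\ref{big}), and because $\alpha(\tau)p(\sigma)^2<z(\tau)\leq\gamma(\tau)$ for $\sigma<\tau$,
\[
D(\sigma_0)\geq\int_{\sigma_0}^\tau\left(\dot\nu-\frac{\alpha(\tau)}{\gamma(\tau)}\dot c\right)d\sigma
=\int_{\sigma_0}^\tau Aa\left(1-\frac{\alpha(\tau)}{\gamma(\tau)}p^2\right)d\sigma>0.
\]
For almost every $\sigma\geq0$, the inequality $J_\sigma(F_\sigma)\geq J_\tau(F)$ reads $\Per F_\sigma\geq Aa+\gamma D$. For $\sigma<0$ we have $\Per F_\sigma\geq A=Aa$. The coarea formula and the Cauchy--Schwarz inequality give, in the sense of measures,
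\[
dD\geq\left(\frac{(\Per F_\sigma)^2}{Aa}-Aa\right)d\sigma .
\]
Hence $D$ stays positive, and $dD\geq2\gamma D\,d\sigma\geq\frac52D\,d\sigma$ for $\sigma\geq0$. So $D$ grows at least like $e^{5\sigma/2}$. But $\psi=O(x^2)$ implies $V(F_\sigma)=O(c(\sigma))=O(e^{2\sigma})$, a contradiction.
\end{proof}

We now use $F$ to lower the energy.

\begin{proposition}\label{deform}
Assume in addition that $R\geq-6$. Let $0<\theta<1$, apply Proposition \ref{var} with $\beta=\theta^2$, and let $M_F$ be the closure of $\hat M\setminus F$. Define $s:M_F\to[\tau,\infty)$ by $\phi(s)=\phi(\tau)\psi$, and put
\[
u=\theta v(s),\qquad\tilde g=e^{-2u}g,\qquad q=e^u\left(1+\theta(\eta(s)-1)\right).
\]
Then $(M_F,\tilde g,q)$ is $(\delta,\theta)$-admissible for some $\delta$ depending only on $\theta$. Moreover, $u_3>0$ and
\begin{equation}\label{drop}
\tilde\mu+q_3=\mu-2u_3,\qquad\fint_N2u_3\geq\frac{\theta^4}2\left(\frac A{|N|}\right)^{3/2}.
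\end{equation}
\end{proposition}

\begin{proof}
Let $P=|\nabla s|$. Since $\phi(s)$ is harmonic, $\Delta s=2TP^2$. From (\ref{ric}) we get
\[
4\Delta v-2|\nabla v|^2=6(\eta^2-1)P^2,\qquad\eta z-\dot\eta=3(\eta^2-1).
\]
The scalar curvature of $\tilde g$ is $\tilde R=e^{2u}(R+4\Delta u-2|\nabla u|^2)$, and
\[
|\nabla q|_{\tilde g}=\theta e^{2u}\left(3(\eta^2-1)-(1-\theta)(\eta-1)z\right)P.
\]
Therefore $Q=e^{-2u}(\tilde R+6q^2-4|\nabla q|_{\tilde g})$ satisfies
\[
Q\geq6\theta(\eta^2-1)(1-P)^2+\theta(1-\theta)\left(2z^2P^2+4(\eta-1)zP-6(\eta-1)^2\right).
\]
By Proposition \ref{model}, $\eta^2-1\geq5(\eta-1)^2$ and $z\geq3(\eta-1)$. It follows that
\[
Q\geq\theta(1-\theta)(\eta-1)^2(48P^2-48P+24)\geq12\theta(1-\theta)(\eta-1)^2.
\]
Also $0\leq q-1\leq C(\eta-1)$ with a universal constant. This proves the first condition in (\ref{dec}).

On $\partial F$ we have $|\nabla\psi|=p(\tau)P$, so (\ref{EL}) gives
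\[
H+2zP=\beta(\gamma+z)-\frac z\beta(P-\beta)^2\leq2\beta\eta.
\]
Hence $\tilde H=e^u(H+2\theta zP)\leq2\theta^2e^u\eta\leq2\theta q$, which is the second condition.

By Propositions \ref{basic} and \ref{model}, $u$ and $q-1$ lie in $x^3C^\infty$, with
\[
q_3=2u_3=\frac\theta2\left(2\phi(\tau)\psi_2\right)^{3/2},\qquad\tilde\mu=\mu-4u_3.
\]
The divergence theorem gives $2\int_N\psi_2=\Capa F$. Now (\ref{drop}) follows from (\ref{EL}) and Jensen's inequality.
\end{proof}

\section{Minimal surfaces anchored at infinity}\label{minsec}

We begin with an estimate on surfaces. Here $K$ is the Gauss curvature and $\kappa$ is the geodesic curvature of the boundary, positive for a convex disc. With $\delta$ and $b$ as in Definition \ref{adm} and $\Lambda>0$, let
\begin{equation}\label{W}
W(\sigma)=\frac{\Lambda\delta\sigma^2}{\Lambda+\delta\sigma^2}.
\end{equation}
If $b=0$ we also allow $W\equiv1$.

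\begin{proposition}\label{surface}
Let $\Sigma$ be a compact, connected, oriented Riemannian surface. Let $\partial_1$ be a boundary circle, of length $L$, and let $\partial_0$ be the rest of the boundary. Given $\lambda>1$, there are $f_*\in[0,\lambda]$ and a Lipschitz function $f\geq0$ with $f=\lambda$ on $\partial_1$ and $|\nabla f|\leq f$, such that
\begin{multline}\label{twod}
\int_\Sigma\left(|\nabla f|^2+(K+3)f^2-W(f)\right)+\int_{\partial\Sigma}\kappa f^2+2b\int_{\partial_0}f^2\\
\leq2\pi f_*^2+2\lambda^2L-\frac L\lambda\left(f_*^3+\int_{f_*}^\lambda W\right).
\end{multline}
\end{proposition}

\begin{proof}
Assume first that $\partial_0=\emptyset$. Let $d$ be the distance to $\partial_1$ and $d_*=\max d$. Take $f_*$ in $(0,\lambda)$, or in $(3^{-1/2},\lambda)$ if $W\equiv1$, and define $\Pi\geq0$ on $[f_*,\lambda]$ by
\[
\sigma\Pi(\sigma)^2=\int_{f_*}^\sigma\left(3\varsigma^2-W(\varsigma)\right)d\varsigma.
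\]
Then $\Pi(\sigma)\leq\sigma$. The integral $\int_{f_*}^\lambda d\sigma/\Pi$ depends continuously on $f_*$. It tends to $\infty$ at the lower end of the range of $f_*$ and to $0$ at the upper end. Choose $f_*$ so that it equals $d_*$. Let $f=\Phi(d)$, where $\Phi$ decreases from $\lambda$ to $f_*$ and solves $\Phi'=-\Pi(\Phi)$.

Put $I(\sigma)=\int_{\partial_1}\kappa+\int_{\{d\leq\sigma\}}K$. By Gauss--Bonnet, $I(d_*)\leq2\pi$. We use the Fiala--Hartman inequality, in the form given in \cite[Chapter 4]{SST} and \cite[Section 2]{BH}. It states that the length $L(\sigma)$ of $\{d=\sigma\}$ has bounded variation, that $L(0+)=L$, and that $dL\leq-I\,d\sigma$ on $(0,d_*)$. Integrating by parts twice,
\begin{align*}
\int_\Sigma Kf^2+\int_{\partial_1}\kappa f^2&=f_*^2I(d_*)-\int_0^{d_*}(\Phi^2)'I\,d\sigma\\
&\leq2\pi f_*^2+2\lambda\Pi(\lambda)L-\int_\Sigma(\Phi^2)''(d).
\end{align*}
Now (\ref{twod}) follows from $(\Phi^2)''-\Phi'^2=3\Phi^2-W(\Phi)$ and $2\lambda\Pi(\lambda)\leq\lambda^2+\Pi(\lambda)^2$.

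In general, close each circle of $\partial_0$ with a geodesic disc of curvature $-b^2$ and of the same circumference. The glued metric is a uniform limit of smooth metrics whose curvature measures converge weakly. So the inequality just proved holds for it, with each seam contributing the sum of the two geodesic curvatures.

We have $W(f)\leq3(1-b^2)f^2$. Hence a disc $B$ of radius $\rho$ contributes to the left-hand side at least
\[
\int_B\left(|\nabla f|^2+2b^2f^2\right)+b\coth(b\rho)\int_{\partial B}f^2\geq b\left(\tanh b\rho+\coth b\rho\right)\int_{\partial B}f^2\geq2b\int_{\partial B}f^2.
\]
In the first step we used that $\cosh(b\,\mathrm{dist})$, with the distance taken from the center, solves $\Delta U=2b^2U$. If $b=0$, the contribution is plainly nonnegative. Restricting $f$ to $\Sigma$ completes the proof.
\end{proof}

Let $(M,g,q)$ be admissible and let $B\subset N$ be a smooth disc. A set $E\subset M$ is {\em anchored at $B$} if, near infinity, it is the side facing $B$ of a normal graph $w$ over $(0,x_0)\times\partial B$ with $|w|+x|\partial w|=O(x^2)$. The area density of such a graph is $x^{-2}(1+O(x^2))$, so the renormalized area
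\[
\mathcal S(E)=\lim_{\varepsilon\to0}\left(\Per\left(E;\mathrm{int}\,M\setminus\{x\leq\varepsilon\}\right)-\frac{|\partial B|_h}\varepsilon\right)
\]
exists. Area lying on $\partial M$ is not counted. By Proposition \ref{basic}(1), these notions depend only on the conformal class of $h$.

Fix an isothermal coordinate $y=e^t(\cos\vartheta,\sin\vartheta)$ on a disc in $N$, and compute $\mu$ and $q_3$ with respect to $|dy|^2$. Let $S(t)$ be the infimum of $\mathcal S$ over the sets anchored at $\{|y|<e^t\}$, and put
\[
G(t)=2e^{3t}\int_0^{2\pi}(\mu+q_3)\,d\vartheta.
\]

\begin{proposition}\label{ode}
The function $S$ is locally Lipschitz. For every $\Lambda>0$ it satisfies, in the sense of distributions,
\begin{equation}\label{ode1}
S''\leq G+\Lambda S+C_\delta(1+\Lambda^{3/2}),
\end{equation}
where $C_\delta$ depends only on $\delta$. If $q\equiv1$ and $b=0$, then also
\begin{equation}\label{ode2}
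S''\leq G+S+2\pi.
\end{equation}
\end{proposition}

\begin{proof}
Fix $t$ and use a metric at infinity equal to $dt^2+d\vartheta^2$ near the circle. In this metric, $G(t)$ is the integral of $2(\mu+q_3)$ over the circle. Let $\Sigma$, $\Sigma_\lambda$, $\partial_\lambda$, $\partial_0$ and $f_0$ be as in Proposition \ref{minimal}, which also gives the Lipschitz property. By the Gauss equation and (\ref{dec}),
\[
-\mathrm{Ric}(\xi,\xi)-|\mathrm{II}|^2\leq K+3q^2-2|\nabla q|-\delta(q-1)^2\quad\text{on }\Sigma.
\]
Apply Proposition \ref{surface} to $\Sigma_\lambda$ with the metric $\hat g=q^2g|_\Sigma$ and with $\partial_1=\partial_\lambda$. Thus $L=\int_{\partial_\lambda}q$ and $|\nabla f|_g\leq qf$. The conformal transformation laws give
\begin{align*}
\int_{\Sigma_\lambda}Kf^2+\int_{\partial\Sigma_\lambda}\kappa f^2&=\int_{\Sigma_\lambda}\hat Kf^2d\hat A+\int_{\partial\Sigma_\lambda}\hat\kappa f^2d\hat\ell-\int_{\Sigma_\lambda}\frac{2f}q\langle\nabla f,\nabla q\rangle,
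\end{align*}
and the last term is at most $\int2|\nabla q|f^2$. By the Cauchy--Schwarz inequality, the function (\ref{W}) satisfies
\[
W(f)q^2\leq\Lambda+\delta(q-1)^2f^2,\qquad\int_0^\infty(\Lambda-W)=\frac\pi2\delta^{-1/2}\Lambda^{3/2}.
\]
We may approximate $f$ in $H^1$ by smooth functions equal to $f_0$ near $\partial_\lambda$. Inserting these facts and (\ref{twod}) in (\ref{second}), we obtain smooth functions $\bar S\geq S$ touching $S$ at $t$ with
\begin{align*}
\bar S''(t)\leq{}&\Lambda\left(|\Sigma_\lambda|-L\right)+\lambda^2\int_{\partial_\lambda}\left(2q-\kappa-\frac{|\nabla f_0|}{f_0}\right)\\
&+2\pi f_*^2+\frac L\lambda\left(\Lambda f_*-f_*^3+\frac\pi2\delta^{-1/2}\Lambda^{3/2}\right)+o(1)
\end{align*}
as $\lambda\to\infty$. By (\ref{bdry}), the first line is at most $\Lambda S(t)+G(t)+o(1)$, and $L/\lambda\to2\pi$. Maximizing over $f_*\geq0$ bounds the second line by $C_\delta(1+\Lambda^{3/2})+o(1)$. So (\ref{ode1}) holds in the sense of upper support functions. As its right-hand side is continuous, it holds in the sense of distributions.

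For (\ref{ode2}) take $W\equiv\Lambda=1$. The term containing $\delta$ is then absent, and $f_*^2+f_*-f_*^3=1-(f_*-1)^2(f_*+1)\leq1$.
\end{proof}

We now integrate these inequalities. For $n\geq1$ let $\Theta(t)=(1+t)^4$ on $[-1,0]$, $\Theta(t)=(1-t/n)^4$ on $[0,n]$, and $\Theta=0$ elsewhere. Put
\[
k'(y)=|y|\,\Theta(\log|y|),\qquad k(y)=k'(y)+\left(2+\frac2n\right)(1-|y|^2)_+.
\]
Both kernels are nonnegative, radial and supported in $\{|y|\leq e^n\}$. Since $\int k'\to\infty$,
\begin{equation}\label{eff}
e_n=\frac{\int k'}{\int k}\to1\quad\text{as }n\to\infty.
\end{equation}

\begin{proposition}\label{local}
If the chart contains $\{|y|\leq e^n\}$, then
\begin{equation}\label{tent}
\left(2+\frac2n\right)S(0)+\int k'(\mu+q_3)\,dy\geq-C(\delta,n).
\end{equation}
If moreover $q\equiv1$ and $b=0$, then
\begin{equation}\label{ent}
S(0)+2\pi\leq\int(1-|y|^2)_+\,\mu\,dy.
\end{equation}
\end{proposition}

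\begin{proof}
Since (\ref{ode1}) holds for every constant $\Lambda$, the measure $S''$ is bounded above by the pointwise infimum of the right-hand sides. So we may take $\Lambda=\Theta''/\Theta$ on $(-1,0)\cup(0,n)$, that is, $\Lambda=12(1+t)^{-2}$ and $\Lambda=12(n-t)^{-2}$ respectively. The function $\Theta\Lambda^{3/2}$ is integrable. Multiply by $\Theta$ and integrate by parts. The integrals containing $S$ cancel, and the jump of $\Theta'$ at $0$ leaves
\[
-\left(4+\frac4n\right)S(0)\leq\int\Theta G\,dt+C.
\]
This is (\ref{tent}).

Now let $q\equiv1$ and $b=0$. As $t\to-\infty$ we have $G=O(e^{3t})$, so the last inequality, translated in $t$, shows that $S$ is bounded below. For the metric $|dy|^2$ at infinity, $g$ agrees with $x^{-2}(dx^2+|dy|^2)$ up to a relative error $O(x^2)$. Using the hemisphere $x^2+|y|^2=e^{2t}$ as a competitor, we get $S(t)+2\pi\leq Ce^{2t}$. By (\ref{ode2}), the function
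\[
Y(t)=S(t)+2\pi-\int_{-\infty}^t\sinh(t-\sigma)G(\sigma)\,d\sigma
\]
satisfies $Y''\leq Y$. Equivalently, $e^tY$ is a concave function of $e^{2t}$. This function tends to zero at the origin and is at most $Ce^{3t}$ near it. Hence $Y\leq0$, and $Y(0)\leq0$ is (\ref{ent}).
\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{main2}}\label{proofsec}

We start with Theorem \ref{main}, assuming first that $A>0$. The constants below depend only on $h$, $\theta$, $n$ and $\varepsilon$. So by Proposition \ref{double} we may replace $M$ by a two-ended manifold $\hat M$ as in Section \ref{varsec}. Let $(M_F,\tilde g,q)$ be given by Proposition \ref{deform}.

Cut off the second end along a slice so far out that the remaining manifold $M'$ contains $M_F$ and has $H<0$ on its boundary. Then $(M',g,1)$ is $(1,0)$-admissible. Fix an isothermal chart containing $\{|y|\leq e^n\}$, and let $S$ and $\tilde S$ be the least renormalized areas for $(M',g)$ and $(M_F,\tilde g)$. A set anchored at a disc in $M'$ restricts to one in $M_F$. Since $\tilde g\leq g$ and the two defining functions agree up to a factor $1+O(x^3)$, we have $\tilde S\leq S$.

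Apply (\ref{ent}) to $(M',g,1)$ and (\ref{tent}) to $(M_F,\tilde g,q)$. With (\ref{drop}), these give
\begin{equation}\label{key}
\int k\mu\,dy\geq\int k'\,2u_3\,dy-C_0,\qquad C_0=C_0(\theta,n),
\end{equation}
in every such chart. Proposition \ref{global} and (\ref{drop}) now yield
\[
\m\geq\left(e_n-\frac\varepsilon2\right)\fint_N2u_3-C\geq\left(e_n-\frac\varepsilon2\right)\frac{\theta^4}2\left(\frac A{|N|}\right)^{3/2}-C,
\]
where we may assume that $\varepsilon/2<e_n$. By (\ref{eff}), choosing $n$ large and $\theta$ close to $1$ gives (\ref{penrose}). If $A=0$, we apply both parts of Proposition \ref{local} to $(M,g,1)$, which gives (\ref{key}) with $u_3=0$, and conclude in the same way. This proves Theorem \ref{main}.

\medskip

For Theorem \ref{main2} it remains to construct examples. Let $\zeta$ be a smooth function equal to $0$ on $[1,2]$ and to $1$ on $[3,\infty)$. On $[r,\infty)\times N$ consider $g=U^{-2}d\rho^2+\rho^2h$, where
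\[
U^2=\rho^2+\zeta(\rho/r)K_h-\frac{2m(\rho)}\rho,\qquad m(\rho)=\frac{r^3}2+Br\left(1-\frac r\rho\right).
\]
For fixed $B$ and large $r$, the function $U^2$ has a simple zero at $\rho=r$ and is positive beyond it. The boundary is thus minimal and the other slices are mean convex, so $A=r^2|N|$. The scalar curvature is given by
\[
\frac{\rho^2}2(R+6)=\left(1-\partial_\rho(\rho\,\zeta(\rho/r))\right)K_h-U\Delta_hU^{-1}+\frac{2Br^2}{\rho^2}.
\]
The first term is bounded and supported in $\rho\leq3r$. The second is $O(\rho^{-2})$ and supported in $\rho\geq2r$. Hence $R\geq-6$ for a suitable $B=B(h)$.

The slices have mean curvature $2U/\rho=2+K_h\rho^{-2}-2m(\infty)\rho^{-3}+O(\rho^{-4})$. They are graphs of size $O(x^2)$ over the level sets of $x$, which affects the mean curvature only at order $x^4$. So $g$ is ALH and, by (\ref{Hexp}), $\mu=r^3/2+Br$. Together with Theorem \ref{main}, this proves Theorem \ref{main2}.

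\begin{proof}[Proof of Corollary \ref{equi}]
Let $\zeta\in C^\infty(N)$ and let $t>0$ be small. By Proposition \ref{basic}(1), Theorem \ref{main} for the metric $(1+t\zeta)^{-2}h$ gives
\[
\liminf_{j\to\infty}\frac1{\m_j}\fint_N(1+t\zeta)\mu_j\geq\left(\fint_N(1+t\zeta)^{-2}\right)^{-1/2}=1+t\fint_N\zeta+O(t^2).
\]
Hence $\liminf\fint\zeta\mu_j/\m_j\geq\fint\zeta$. Replacing $\zeta$ by $-\zeta$ gives the opposite bound.
\end{proof}

\appendix

\section{The asymptotic behavior of the minimal surfaces}\label{asymp}

We keep the notation of Section \ref{minsec}. Fix $t_0$, use a metric at infinity equal to $dt^2+d\vartheta^2$ near the circle $\{t=t_0\}$, and compute $\mu$ in this metric. The existence argument follows Anderson \cite{An}.

\begin{proposition}\label{minimal}
The function $S$ is locally Lipschitz, and $S(t_0)$ is attained by a set whose boundary is a smooth minimal surface meeting $\partial M$ orthogonally. Let $\Sigma$ be its noncompact component, with outward normal $\xi$, second fundamental form $\mathrm{II}$ and boundary $\partial_0\subset\partial M$. Near infinity put $f_0=\langle\partial_t,\xi\rangle$. For large $\lambda$, the curve $\partial_\lambda=\{f_0=\lambda\}$ cuts off a compact connected part $\Sigma_\lambda$ of $\Sigma$. On $\partial_\lambda$ we have $\lambda x=1+O(x^2)$, and
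\begin{equation}\label{bdry}
\begin{gathered}
|\partial_\lambda|=2\pi\lambda+o(1),\qquad|\Sigma_\lambda|\leq2\pi\lambda+S(t_0)+o(1),\\
\kappa+\frac{|\nabla f_0|}{f_0}=2-2\mu x^3+O(x^4).
\end{gathered}
\end{equation}
For every smooth $f$ on $\Sigma$ equal to $f_0$ outside $\Sigma_\lambda$, there is a smooth function $\bar S\geq S$ near $t_0$ with $\bar S(t_0)=S(t_0)$ and
\begin{multline}\label{second}
\bar S''(t_0)=\int_{\Sigma_\lambda}\left(|\nabla f|^2-\left(\mathrm{Ric}(\xi,\xi)+|\mathrm{II}|^2\right)f^2\right)\\
+\int_{\partial_0}(\kappa+H_{\partial M})f^2-\int_{\partial_\lambda}f_0|\nabla f_0|+o(1).
\end{multline}
Here $o(1)$ refers to $\lambda\to\infty$ and does not depend on $f$.
\end{proposition}

\begin{proof}
Let $B=\{t<t_0\}$. Minimize the perimeter in $\mathrm{int}\,M$ among the sets that agree with $(0,\varepsilon)\times B$ on $\{x<\varepsilon\}$. For $y_0\in N$ and small $\rho$, the caps
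\[
\{d_h(\cdot,y_0)^2+(x+\rho/2)^2<\rho^2\}
\]
have mean curvature $-1+O(\rho)$ with respect to their outward normal. They are therefore barriers as long as they avoid $(0,x_0)\times\partial B$. This confines the boundary of the minimizer to $|t-t_0|\leq Cx$ for $x\leq x_1$.

To improve this, note that the mean curvature of a graph $t=\mathrm{const}+w(x)$ is a positive multiple of
\[
2w'-\varsigma xw''+O(x^3+x^2|w'|),\qquad0<\varsigma\leq1.
\]
For $w=C'(x^3-x^{7/2})$ and $C'\geq1$, this is at least $C'(\frac74x^{5/2}-O(x^3))$. After decreasing $x_1$ and choosing $C'$ large, these graphs and their mirror images are barriers. They give $|t-t_0|\leq C'x^3$.

Let $\varepsilon\to0$. The limit $E$ is locally perimeter minimizing, so its boundary is smooth and meets $\partial M$ orthogonally \cite{Gr}. In unit balls near infinity, $\partial E$ lies within distance $O(x^2)$ of the cylinder $\{t=t_0\}$ and separates its two sides. By De Giorgi's theorem and Schauder estimates, it is a graph $t=t_0+w(x,\vartheta)$ with
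\[
(x\partial)^jw=O(x^3)\quad\text{for all }j,
\]
locally uniformly in $t_0$. Interpolating between two anchored graphs on $\varepsilon\leq x\leq2\varepsilon$ changes the area by $O(\varepsilon)$, so $\mathcal S(E)=S(t_0)$. Moving the graph by $\partial_t$, cut off in the region $x<x_1$, shows that $S$ is locally Lipschitz.

Up to relative errors $O(x^4)$, which persist under $x\partial$, the induced metric and $f_0$ are
\[
x^{-2}\left(dx^2+(h_x)_{\vartheta\vartheta}\,d\vartheta^2\right),\qquad f_0=x^{-1}\sqrt{\det h_x/(h_x)_{\vartheta\vartheta}},
\]
with the coefficients evaluated at $t=t_0$. This gives $xf_0=1+O(x^2)$ and the first line of (\ref{bdry}). The unit vector $\mathbf n=\nabla f_0/|\nabla f_0|$ is $-x\partial_x+x^4\zeta\,\partial_\vartheta$, with $\zeta$ smooth up to $x=0$, plus a term of length $O(x^4)$. Hence
\[
\kappa+\frac{|\nabla f_0|}{f_0}=\frac{\mathrm{div}_\Sigma(f_0\mathbf n)}{f_0}=2-x\partial_x\log\sqrt{\det h_x}+O(x^4).
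\]
By (\ref{Hexp}), this is the second line of (\ref{bdry}).

Finally, choose a vector field $X$ that is tangent to $\partial M$, equals $\partial_t$ near the end of $\Sigma$, vanishes near the other components of $\partial E$, and satisfies $\langle X,\xi\rangle=f$. Its flow for time $\sigma$ takes $E$ to a set anchored at $\{t<t_0+\sigma\}$. Let $\bar S(t_0+\sigma)$ be the renormalized area of that set.

We differentiate the first variation formula on the part of $\Sigma$ outside $\{x<\varepsilon\}$. The boundary term at $x=\varepsilon$ has the form $\int x^{-2}w_x(1+O(x^2))\,d\vartheta$, and it depends on $\sigma$ only through $h_x$. Since $\partial_th_x=O(x^2)$, its $\sigma$-derivative is $O(\varepsilon^2)$. For the same reason, the variation of the mean curvature,
\[
\partial_\sigma H=-\Delta f-\left(\mathrm{Ric}(\xi,\xi)+|\mathrm{II}|^2\right)f,
\]
is $O(x^3)$. Thus $f_0\,\partial_\sigma H$ is integrable at infinity, and its integral over $\Sigma\setminus\Sigma_\lambda$ is $o(1)$. Integrating by parts on $\Sigma_\lambda$ and adding the usual free boundary term gives (\ref{second}).
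\end{proof}

\section{From the local inequality to the total mass}\label{glob}

\begin{proposition}\label{global}
Let $\mu$ and $u_3\geq0$ be continuous functions on $N$ which are multiplied by $e^{-3\omega}$ when $h$ is replaced by $e^{2\omega}h$. Assume that (\ref{key}) holds in every isothermal chart containing $\{|y|\leq e^n\}$. Then, for every $\varepsilon>0$,
\[
\int_N\mu\geq(e_n-\varepsilon)\int_N2u_3-C(h,n,\varepsilon,C_0).
\]
\end{proposition}

\begin{proof}
We write the constant function $1$ as a nonnegative superposition of rescaled copies of $k$. Choose finitely many isothermal charts onto $\{|y|<3\}$, with $h=e^{2\omega_i}|dy|^2$, and a partition of unity $\chi_i$ supported in their unit discs. Let $\mu^i$ and $u_3^i$ be the two functions computed with respect to $|dy|^2$ in the $i$-th chart. Then $\int_Ne^{\omega_i}\varphi\,\mu=\int\varphi\,\mu^i\,dy$ for $\varphi$ supported in that chart, and likewise for $u_3$.

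Let $\rho<1/4$ and $\rho_j=4^{-j}\rho$. Let $\Tc_j$ be convolution with $k$, rescaled to have support of radius $\rho_j$ and integral $1$. Let $\Tc'$ be convolution with $k'$, rescaled to have support of radius $\rho$ and integral $e_n$. On $\{|y|\leq2\}$, (\ref{key}) gives
\begin{equation}\label{scaled}
\Tc_0\mu^i\geq\Tc'(2u_3^i)-C\rho^{-3},\qquad\Tc_j\mu^i\geq-C\rho_j^{-3}.
\end{equation}

For $\varphi$ supported in the unit disc, put $w_0=\varphi$ and $w_{j+1}=(I-\Tc_j)w_j$. All $w_j$ are supported in $\{|y|\leq3/2\}$. The operators $I-\Tc_j$ commute and have norm at most $2$ on $C^0$. As the kernels are radial, they have norm $O(\rho_j^2)$ from $C^{l+2}$ to $C^l$. Using the latter bound for the last two factors, or for the only factor if $j=1$, we get
\[
|w_j|\leq C\rho^22^{-7j}\|\varphi\|_{C^4}\quad(j\geq1),\qquad\varphi=\sum_{j\geq0}\Tc_jw_j.
\]

Fix a cutoff function $\zeta\geq0$, equal to $1$ on $\{|y|\leq3/2\}$ and supported in $\{|y|<2\}$. For a constant $B$ set
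\[
c_j=B\rho^22^{-7j},\qquad Z=\sum_ie^{\omega_i}\sum_{j\geq1}c_j\Tc_j\zeta,\qquad\varphi_i=e^{-\omega_i}\chi_i(1-Z).
\]
Then $\|Z\|_{C^4}\leq CB\rho^2$. As long as this is at most $1/2$, the functions $\varphi_i$ are nonnegative and bounded in $C^4$ independently of $B$ and $\rho$. We may therefore fix first $B$ and then $\rho$ so that the functions $w_{ij}$ associated with $\varphi_i$ satisfy $|w_{ij}|\leq c_j\zeta$ for $j\geq1$. We obtain
\[
1=\sum_ie^{\omega_i}\Big(\Tc_0\varphi_i+\sum_{j\geq1}\Tc_j(w_{ij}+c_j\zeta)\Big),
\]
where each $\Tc_j$ acts on a nonnegative function.

Multiply this identity by $\mu$, integrate, and use (\ref{scaled}). Since $\sum_jc_j\rho_j^{-3}<\infty$,
\[
\int_N\mu\geq\int_N2u_3\sum_ie^{\omega_i}\Tc'\varphi_i-C.
\]
Finally, $\sum_ie^{\omega_i}\Tc'\varphi_i=e_n+O(\rho^2)$ uniformly on $N$. The proposition follows by taking $\rho$ small.
\end{proof}

\begin{thebibliography}{LLOSV}

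\bibitem[Am]{Am} L. Ambrozio, On perturbations of the Schwarzschild anti-de Sitter spaces of positive mass, Comm. Math. Phys. 337 (2015).

\bibitem[An]{An} M. Anderson, Complete minimal varieties in hyperbolic space, Invent. Math. 69 (1982).

\bibitem[ACKS]{ACKS} I. Athanasopoulos, L. Caffarelli, C. Kenig, S. Salsa, An area-Dirichlet integral minimization problem, Comm. Pure Appl. Math. 54 (2001).

\bibitem[Br]{Br} H. Bray, Proof of the Riemannian Penrose inequality using the positive mass theorem, J. Differential Geom. 59 (2001).

\bibitem[BH]{BH} S. Brendle, P.-K. Hung, Systolic inequalities and the Horowitz--Myers conjecture, arXiv:2406.04283.

\bibitem[BMN]{BMN} S. Brendle, F. C. Marques, A. Neves, Deformations of the hemisphere that increase scalar curvature, Invent. Math. 185 (2011).

\bibitem[CC]{CC} L. Caffarelli, A. C\'ordoba, An elementary regularity theory of minimal surfaces, Differential Integral Equations 6 (1993).

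\bibitem[CDW]{CDW} P. T. Chru\'sciel, E. Delay, R. Wutte, Hyperbolic energy and Maskit gluings, arXiv:2112.00095.

\bibitem[CH]{CH} P. T. Chru\'sciel, M. Herzlich, The mass of asymptotically hyperbolic Riemannian manifolds, Pacific J. Math. 212 (2003).

\bibitem[CS]{CS} P. T. Chru\'sciel, W. Simon, Towards the classification of static vacuum spacetimes with negative cosmological constant, J. Math. Phys. 42 (2001).

\bibitem[CW]{CW} P. T. Chru\'sciel, R. Wutte, Positivity of holographic energy, arXiv:2604.08183.

\bibitem[DGS]{DGS} M. Dahl, R. Gicquaud, A. Sakovich, Penrose type inequalities for asymptotically hyperbolic graphs, Ann. Henri Poincar\'e 14 (2013).

\bibitem[dLG]{dLG} L. L. de Lima, F. Gir\~ao, An Alexandrov--Fenchel-type inequality in hyperbolic space with an application to a Penrose inequality, Ann. Henri Poincar\'e 17 (2016).

\bibitem[Gi]{Gi} G. W. Gibbons, Some comments on gravitational entropy and the inverse mean curvature flow, Classical Quantum Gravity 16 (1999).

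\bibitem[Gro]{Gro} M. Gromov, Four lectures on scalar curvature, arXiv:1908.10612.

\bibitem[Gr]{Gr} M. Gr\"uter, Optimal regularity for codimension one minimal surfaces with a free boundary, Manuscripta Math. 58 (1987).

\bibitem[HM]{HM} G. Horowitz, R. Myers, The AdS/CFT correspondence and a new positive energy conjecture for general relativity, Phys. Rev. D 59 (1999).

\bibitem[HI]{HI} G. Huisken, T. Ilmanen, The inverse mean curvature flow and the Riemannian Penrose inequality, J. Differential Geom. 59 (2001).

\bibitem[KL]{KL} J. Koeller, S. Leichenauer, Holographic proof of the quantum null energy condition, Phys. Rev. D 94 (2016).

\bibitem[LLOSV]{LLOSV} N. Lashkari, J. Lin, H. Ooguri, B. Stoica, M. Van Raamsdonk, Gravitational positive energy theorems from information inequalities, arXiv:1605.01075.

\bibitem[LN]{LN} D. A. Lee, A. Neves, The Penrose inequality for asymptotically locally hyperbolic spaces with nonpositive mass, Comm. Math. Phys. 339 (2015).

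\bibitem[MM]{MM} R. Mazzeo, R. Melrose, Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature, J. Funct. Anal. 75 (1987).

\bibitem[Ne]{Ne} A. Neves, Insufficient convergence of inverse mean curvature flow on asymptotically hyperbolic manifolds, J. Differential Geom. 84 (2010).

\bibitem[O]{O} OpenAI, The Penrose inequality for maximal asymptotically hyperbolic initial data, preprint (2026), github.com/openai/math.

\bibitem[SST]{SST} K. Shiohama, T. Shioya, M. Tanaka, The geometry of total curvature on complete open surfaces, Cambridge University Press, 2003.

\bibitem[Ta]{Ta} I. Tamanini, Boundaries of Caccioppoli sets with H\"older-continuous normal vector, J. Reine Angew. Math. 334 (1982).

\end{thebibliography}

\end{document}
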